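\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\ch}{ch}
\newcommand{\nc}{\newcommand}
\nc{\Z}{\mathbf{Z}}
\nc{\Q}{\mathbf{Q}}
\nc{\R}{\mathbf{R}}
\nc{\C}{\mathbf{C}}
\nc{\A}{\mathbf{A}}
\nc{\g}{\mathfrak{g}}
\nc{\ot}{\otimes}
\nc{\La}{\Lambda}
\nc{\la}{\lambda}
\nc{\Om}{\Omega}
\nc{\vep}{\varepsilon}
\nc{\vphi}{\varphi}
\nc{\eit}{\tilde{e}_i}
\nc{\fit}{\tilde{f}_i}
\nc{\oP}{\bar{P}}
\nc{\cH}{\mathcal{H}}
\nc{\cF}{\mathcal{F}}
\nc{\cE}{\mathcal{E}}
\nc{\bH}{\mathbf{H}}
\nc{\bD}{\mathbf{D}}
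\nc{\disc}{\mathbb{D}}
\nc{\hL}{\widehat{L}}
\nc{\tV}{\widetilde{V}}

\begin{document}

\title[Perfect crystals and ground states]
{Perfect crystals and the ground states of integrable spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, for all $0<q<1$, that the spin chain attached to a perfect
Kirillov--Reshetikhin crystal of level $l$ has a pure gapped ground state
for each dominant weight $\la$ of level $l$. Its space of states on the
half-line is the highest weight module $V(\la)$, and its correlation
functions are traces of vertex operators.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{KMN1,KMN2}, Kang, Kashiwara, Misra, Miwa, Nakashima and
Nakayashiki used Kashiwara's theory of crystal bases \cite{K91} to
introduce \emph{perfect crystals}. If a finite dimensional module $V$ over
a quantum affine algebra has a perfect crystal $B$ of level $l$, then
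every highest weight crystal $B(\la)$ of level $l$ is a set of \emph{paths}
in $\cdots\ot B\ot B$. Hong and Kang \cite{HK} turned the level one paths
of type $C_2^{(1)}$ into \emph{Young walls}, and Kang \cite{Kang} treated
the other classical types.

The motivation for this theory came from solvable lattice models.
Baxter's corner transfer matrix argument \cite{Bax} predicts that
1-point functions are sums over paths, and hence quotients of string
functions by characters \cite{KMN1}. Davies, Foda, Jimbo, Miwa and
Nakayashiki \cite{DFJMN} proposed that the path realization persists
for $q\ne0$. In their picture the half-infinite spin chain
$\cdots\ot V\ot V$ is $V(\la)$, the whole chain is $V(\la)\ot V(\la)^*$,
and the ground state is the canonical element. This is the working
hypothesis of the vertex operator approach \cite{IIJMNT,DO,JM}. It
produces formal eigenvectors of the Hamiltonian, but it does not show that
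$V(\la)$ is the space of states of the chain, or that the canonical element
has the lowest energy.

More is known for the XXZ chain, which is the case of type $A_1^{(1)}$ and
level one. Its correlation functions were derived again by the Bethe
ansatz in \cite{KMT}, and the condensation of Bethe roots used there was
proved in \cite{Koz}. N\'eel order in the whole massive regime was proved
in \cite{ADW}; see \cite{DGHMT} for the six-vertex model. Etingof \cite{Et}
studied infinite compositions of its vertex operators as formal series
in $q$. For general chains there is perturbation theory near $q=0$
\cite{DFF}. As far as we know, the hypothesis of \cite{DFJMN} has not been
proved for a general perfect crystal at any $q\ne0$.

The aim of this paper is to prove it for every perfect
Kirillov--Reshetikhin module and every $0<q<1$. This covers all levels in
the nonexceptional types and level one in every affine type. We show that
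the observables of the half-infinite chain act irreducibly on the Hilbert
completion of $V(\la)$, and that the traces of vertex operators define
pairwise distinct pure ground states with a spectral gap and exponential
clustering (Theorem~\ref{thm:main}). In particular, the eigenvalues of the
density matrix of the half-chain are read off from the paths or the Young
walls. For the XXZ chain we also show that the spectrum above these ground
states lies in the spinon bands predicted by the Bethe ansatz
(Theorem~\ref{thm:xxz}).

The proof has two parts. First, the path realization makes the vertex
operator unitary as a formal series in $q$, and the quantum
Knizhnik--Zamolodchikov equation carries this to real $q$. Second, the
transfer matrix is unitary on both boundary circles of an annulus and
analytic across them, so that the energy is a sum of Poisson kernels.
This way of obtaining positive energy is modeled on the theorems of
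Borchers and Wiesbrock in quantum field theory \cite{Bor,Wie}. The
description of eigenvalues by their zeros comes from the inversion
relation method \cite{Bax,KZ}, where the analyticity is assumed.

Two questions are left open. We do not prove that the chain has no other
periodic pure ground states. We also do not determine which of the allowed
excitations actually occur, or with what multiplicities.

\section{The quantum affine algebras}

Let $\g$ be an affine Kac--Moody algebra, twisted or not, with simple
roots $\alpha_i$, simple coroots $h_i$ and fundamental weights $\La_i$
$(i\in I)$. Let $\delta$ be the null root and $c$ the canonical central
element. We choose the node $0$ so that $\alpha_0$ has coefficient $1$ in
$\delta$. Let $\oP=\bigoplus_i\Z\La_i$ be the lattice of classical weights,
and $\oP_l^+$ the set of dominant ones of level $l$. Fix an invariant form
with $s_i=(\alpha_i,\alpha_i)/2\in\Z_{>0}$, and set $q_i=q^{s_i}$,
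$\rho=\sum_i\La_i$ and $N=(\rho,\delta)$.

Let $U=U_q'(\g)$ be the quantum affine algebra over $\R(q)$ with
generators $e_i$, $f_i$, $K_i^{\pm1}$. We extend scalars to $\C$ when
necessary. We use the coproduct and the anti-involution given by
\begin{gather*}
\Delta e_i=e_i\ot K_i^{-1}+1\ot e_i,\qquad
\Delta f_i=f_i\ot1+K_i\ot f_i,\qquad \Delta K_i=K_i\ot K_i,\\
e_i^*=q_i^{-1}K_i^{-1}f_i,\qquad f_i^*=q_i^{-1}K_ie_i,\qquad K_i^*=K_i .
\end{gather*}
For a module $M$, let $M_z$ be the same space with $e_i$ and $f_i$ acting
as $z^{s_i}e_i$ and $z^{-s_i}f_i$. Up to a diagonal change of basis, this
is the twist $e_0\mapsto xe_0$, $f_0\mapsto x^{-1}f_0$ by the
\emph{homogeneous parameter} $x=z^N$.

Let $\A'$ be the ring of functions in $\R(q)$ with no pole in the
interval $(0,1)$.

\begin{defi}\hfill

(a) A symmetric bilinear form on a module is \emph{admissible} if
$(yu,v)=(u,y^*v)$ for all $y\in U$.

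(b) A module with an admissible form is \emph{unitary} if it has a weight
basis whose $\A'$-span is stable under $e_i$, $f_i$, and whose Gram matrix
has entries in $\A'$ and is positive definite for each $q\in(0,1)$.
The vectors in this span are called \emph{regular}.
\end{defi}

\noindent
The product of admissible forms on a tensor product is admissible.

For $\la\in\oP_l^+$, let $V(\la)$ be the irreducible highest weight module,
with highest weight vector $u_\la$ and crystal basis $(L(\la),B(\la))$. It
has a unique admissible form with $(u_\la,u_\la)=1$, and $B(\la)$ is
orthonormal at $q=0$ \cite{K91}. The Weyl--Kac character formula holds
whenever $q$ is not a root of unity. Hence the form stays nondegenerate on
$(0,1)$, and by continuity $V(\la)$ is unitary.

We grade $V(\la)$ by the affine weights $\beta\in\la-\sum_i\Z_{\ge0}\alpha_i$,
and define the \emph{degree operator} $D$ to be $(\rho,\la-\beta)$ on
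$V(\la)_\beta$. An affine weight is determined by its classical weight and
its degree. The series $Z_\la=\tr_{V(\la)}q^{2D}$ converges for $0<q<1$.

\section{Perfect crystals}

For an element $b$ of a classical crystal, put
$\vep(b)=\sum_i\vep_i(b)\La_i$ and $\vphi(b)=\sum_i\vphi_i(b)\La_i$.

\begin{defi}[\cite{KMN1}]
A finite crystal $B$ is \emph{perfect of level $l>0$} if

(i) $B\ot B$ is connected,

(ii) $\wt(B)\subset\la_0-\sum_{i\ne0}\Z_{\ge0}\alpha_i$ for a weight
$\la_0$ of multiplicity one,

(iii) $\langle\vep(b),c\rangle\ge l$ for all $b\in B$,

(iv) $\vep$ and $\vphi$ map the \emph{minimal} elements, that is, those
with equality in (iii), bijectively onto $\oP_l^+$.
\end{defi}

Let $W^{(r)}_s$ be the Kirillov--Reshetikhin module, with the
normalization and the admissible form of \cite[\S3]{OS}. We call it
\emph{perfect of level $l$} if it has a crystal pseudobase $(L,B)$ which
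is orthonormal at $q=0$ and whose crystal is perfect of level $l$. A
pseudobase is a crystal basis up to signs, and the signs will play no role.

\begin{thm}[\cite{KMN2,OS,FOS,BFKL}]
If $\g$ is of nonexceptional type, then $W^{(r)}_{c_rl}$ is perfect of level
$l$ for all $r$ and $l$. Here $c_r=2$ for the short nodes of $B_n^{(1)}$
and $C_n^{(1)}$, and $c_r=1$ otherwise. In every affine type, some
fundamental module is perfect of level one.
\end{thm}

For a module $M$, let $M^\vee$ be the same space with $e_i,f_i,K_i$ acting
as $-f_i,-e_i,K_i^{-1}$. An admissible form on $M$ is admissible on
$M^\vee$. If it is nondegenerate, it identifies $(M^\vee)_{q^{-1}}$ with
the dual of $M$. A pseudobase of $M$ is a pseudobase of $M^\vee$ with the
arrows reversed, and this preserves perfectness. By a \emph{perfect
representation} we mean $W$ or $W^\vee$, where $W$ is a perfect
Kirillov--Reshetikhin module.

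\begin{lem}\label{lem:unitary}
A perfect representation is unitary. It is a subquotient of a tensor
product of fundamental modules whose homogeneous parameters have the form
$\zeta q^k$, with $\zeta$ a root of unity and $k\in\Q$.
\end{lem}
\begin{proof}
The second assertion holds for $W=W^{(r)}_s$ by construction, and it is
preserved by duals \cite{AK}. The highest weight vector of $W$ generates an
$\A'$-lattice under the $e_i$ and $f_i$, because the fundamental modules
have integral forms. The form takes values in $\A'$ on this lattice
\cite[\S3]{OS}. The specialization at $q\in(0,1)$ has the
Kirillov--Reshetikhin module at $q$ as a quotient. The character of the
latter is the same for all $q$ that are not roots of unity \cite{H06,H10}.
So the specialization is irreducible, and its form is nondegenerate. The
form is positive definite near $q=0$, and hence on $(0,1)$. The same
lattice serves for $W^\vee$.
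\end{proof}

From now on, $V$ is a perfect representation of level $l$ with pseudobase
$(L,B)$. For $\la\in\oP_l^+$, let $b_\la$ be the minimal element with
$\vphi(b_\la)=\la$, and set $\sigma\la=\vep(b_\la)$. Then $\sigma$ is a
permutation of $\oP_l^+$, and the permutation attached to $V^\vee$ is
$\sigma^{-1}$. The path realization is obtained by iterating the following
isomorphism.

\begin{thm}[\cite{KMN1}, see also {\cite[Chapter 10]{HKbook}}]\label{thm:path}
There is an isomorphism of crystals $B(\la)\cong B(\sigma\la)\ot B$ sending
$u_\la$ to $u_{\sigma\la}\ot b_\la$.
\end{thm}

\section{Vertex operators}

In this section $q$ is an indeterminate, and $\ord$ is the order of
vanishing at $q=0$. We fix $\la\in\oP_l^+$ and write $\mu=\sigma\la$,
$\mu_i=\mu(h_i)$ and $\tV(\mu)=\prod_\beta V(\mu)_\beta$.

By \cite{FR,DJO}, the $U$-linear maps $\Phi:V(\la)\to\tV(\mu)\ot V$
correspond bijectively to the vectors $w\in V_{\la-\mu}$ satisfying
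\begin{equation}\label{eq:lead}
e_i^{\mu_i+1}w=0\qquad(i\in I),
\end{equation}
through $\Phi u_\la=u_\mu\ot w+(\text{terms of positive degree})$.
Their compatibility with crystal bases was proved in \cite{DJO} using a
global basis of $V$. We give a proof that does not need one.

\begin{lem}
The solutions of \eqref{eq:lead} form a line, spanned by a vector
$w_\la\in L$ that lifts $b_\la$.
\end{lem}
\begin{proof}
We may extend scalars to $\R[[q]]$. Let $M=L_{\la-\mu}$, and let $M_i$ be
the kernel of $e_i^{\mu_i+1}$ on $M$. It is a direct summand, whose
reduction modulo $q$ is spanned by
$B_i=\{b\in B_{\la-\mu}\mid\vep_i(b)\le\mu_i\}$. Perfectness gives
$\bigcap_iB_i=\{b_\la\}$. So it suffices to show that
$\bigcap_iM_i\ne0$.

Suppose $\#I=2$. Then every element of $B_{\la-\mu}$ is minimal: in type
$A_1^{(1)}$ all elements of $B$ are minimal, and in type $A_2^{(2)}$ the
minimal elements are those of weight zero \cite{FOS}. Hence
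$B_0\cup B_1=B_{\la-\mu}$, and the sum of the ranks of $M_0$ and $M_1$
exceeds the rank of $M$.

Suppose $\#I\ge3$. Each pair $\{i,j\}$ is of finite type. The upper global
basis for the corresponding subalgebra \cite{K93} shows that $M_i\cap M_j$
has rank $\#(B_i\cap B_j)$. Thus the map
$M/(M_i\cap M_j)\to M/M_i\oplus M/M_j$ is injective modulo $q$, and
\begin{equation}\label{eq:cap}
(M_i+q^nM)\cap(M_j+q^nM)=M_i\cap M_j+q^nM .
\end{equation}
Let $w$ be a lift of $b_\la$ lying in $M_i+q^nM$ for all $i$. For $n=1$,
any lift will do. Write $w\equiv q^ny_i$ modulo $M_i$. For $b\notin B_i$,
the coefficient of $b$ in the reduction of $y_i$ is well defined, and by
\eqref{eq:cap} it is the same for all $i$ with $b\notin B_i$. Choose
$y\in M$ with these coefficients. Then $w-q^ny\in M_i+q^{n+1}M$ for all
$i$. The limit of this process lies in $\bigcap_iM_i$.
\end{proof}

We scale $w_\la$ so that it is also regular and does not vanish on $(0,1)$.
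The corresponding map $\Phi$ is the \emph{vertex operator}. For $v\in V$,
put $\Phi_v=(1\ot(v,\cdot\,))\Phi$. The $U$-linearity of $\Phi$ reads
\begin{equation}\label{eq:int}
\Phi_ve_i=e_i\Phi_{K_i^{-1}v}+\Phi_{e_i^*v},\quad
\Phi_vf_i=f_i\Phi_v+K_i\Phi_{f_i^*v},\quad
\Phi_vK_i=K_i\Phi_{K_iv}.
\end{equation}
By induction on the degrees, these relations give $(u',\Phi_vu)\in\A'$ for
regular $u$, $u'$, $v$. They also show that
$\Phi(z)=(z^D\ot1)\Phi z^{-D}$ is $U$-linear with values in
$\tV(\mu)\ot V_z$. We denote transposes with respect to the admissible forms
by a star.

\begin{lem}\label{lem:cross}
The operators $\Psi_v=q^D\Phi_v^*q^{-D}$ are the components of the vertex
operator $\Psi:V(\mu)\to\tV(\la)\ot V^\vee$ with leading vector $w_\la$.
\end{lem}
\begin{proof}
Transposing \eqref{eq:int} gives
\begin{equation*}
\Phi_v^*e_i=e_i\Phi^*_{K_iv}-q_i^{-1}\Phi^*_{f_i^*v},\quad
\Phi_v^*f_i=f_i\Phi_v^*-q_iK_i\Phi^*_{e_i^*v},\quad
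\Phi_v^*K_i=K_i\Phi^*_{K_i^{-1}v}.
\end{equation*}
Conjugation by $q^D$ multiplies $e_i$ by $q_i^{-1}$ and $f_i$ by $q_i$, so
it removes the factors $q_i^{\pm1}$. The result is \eqref{eq:int} for
$V^\vee$. Finally, $(u_\la,\Psi_vu_\mu)=(v,w_\la)$.
\end{proof}

Let $\hL(\la)$ be the $q$-adic completion of $L(\la)$. It consists of the
sums $\sum_\beta y_\beta$ in which $y_\beta\in\C[[q]]\ot L(\la)_\beta$ tends
to zero $q$-adically.

\begin{prop}\label{prop:formal}
The vertex operator extends to an isomorphism $\hL(\la)\to\hL(\mu)\ot L$
commuting with the Kashiwara operators. Moreover, $\Phi^*=g_\la\Phi^{-1}$
for some $g_\la\in1+q\R[[q]]$.
\end{prop}
\begin{proof}
Write $\Phi u_\la=\sum_\beta y_\beta$ with $y_\beta\in V(\mu)_\beta\ot V$.
We claim that $\ord y_\beta\ge(\rho,\mu-\beta)$, where the order is taken
relative to $L(\mu)\ot L$. We use induction on the degree.

Let $\beta\ne\mu$ and $y_\beta\ne0$. The leading term of $y_\beta$ involves
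some $b'\ot b$, and $k=\vep_i(b')>0$ for some $i$. Decompose $L(\mu)$ and $L$
into $i$-strings lifting those of the crystals. The projection of
$\Phi u_\la$ to the product of the strings through $b'$ and $b$ is a vector
$\sum_{j=0}^r a_jf_i^{(j)}u\ot f_i^{(r-j)}v$ killed by $e_i$. Here $u$ and
$v$ have $i$-weights $m,n\ge r$, and $\ord a_k=\ord y_\beta$. We have
\begin{equation*}
a_j\,[m-j+1]_i\,q_i^{-n+2(r-j)}+a_{j-1}\,[n-r+j]_i=0,
\end{equation*}
so that $\ord a_j-\ord a_{j-1}=s_i(m-r+1)\ge s_i$. Hence
$\ord y_\beta\ge ks_i+\ord y_{\beta+k\alpha_i}$, which proves the claim.

Thus $\Phi u_\la$ lies in $\hL(\mu)\ot L$ and lifts $u_\mu\ot b_\la$. For a
fixed $i$, the space $\tV(\mu)\ot V$ is the product of the finite
dimensional blocks $\bigoplus_kV(\mu)_{\beta+k\alpha_i}\ot V$. The operators
$\eit$ and $\fit$ preserve the crystal lattice of each block, so they
preserve $\hL(\mu)\ot L$. Since $L(\la)$ is generated from $u_\la$ by the
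$\fit$, it is mapped into $\hL(\mu)\ot L$. By Theorem~\ref{thm:path} this map
is bijective modulo $q$. Hence it gives an isomorphism of the completions.

Summing over the blocks, we see that $(\Phi u,\Phi u')$ is an admissible
form on $V(\la)$. It is therefore $g_\la(u,u')$, where
$g_\la=(\Phi u_\la,\Phi u_\la)$.
\end{proof}

\section{Path realization of highest weight modules}

We now carry Proposition~\ref{prop:formal} over to real values of $q$.
Multiplying the invariant form by a positive integer replaces $q$ and $z$
by their roots and does not affect the results of this section. We do this,
if necessary, to make all the exponents of $q$ below integers. Let $\disc$
be the open unit disc.

\begin{defi}
A series $F=\sum_nF_n(q)x^n\in\C(q)[[x]]$ is \emph{tame} if $\Pi F$ converges
locally uniformly on $(\disc\setminus S)\times\C$ for some finite set
$S\ni0$ and some product
\begin{equation*}
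\Pi=\prod_j(1-\zeta_jq^{k_j}x).
\end{equation*}
Here the $\zeta_j$ are roots of unity, the $k_j$ are integers, and
$\sum_j|q|^{k_j}<\infty$ for $0<|q|<1$.
\end{defi}

\noindent
The tame series form a $\C(q)$-algebra, which is stable under
$x\mapsto\zeta q^kx$.

\begin{lem}\label{lem:transfer}
Let $F$ be tame. Suppose that the $F_n$ have no poles in $(0,1)$ and tend to
zero $q$-adically. Let $k\ge1$ be a lower bound for the positive exponents
$k_j$, and put $O=(\disc\setminus S)\cup[0,1)$. Then, for some $m$, the
series $q^mF$ converges locally uniformly on $\{q\in O,\ |q^kx|<1\}$. For a
constant $x$ with $|x|\le1$, the expansion of its sum at $q=0$ is its
$q$-adic sum.
\end{lem}
\begin{proof}
For large $m$, the coefficients of $G=q^m\Pi F$ are holomorphic on $O$ and
tend to zero $q$-adically. By the maximum principle, $G$ converges locally
uniformly on $O\times\C$.

Write $\Pi=\Pi_-\Pi_+$, where $\Pi_-$ is the product of the finitely many
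factors with $k_j\le0$. Its roots $x_j(q)=\zeta_j^{-1}q^{-k_j}$ lie in
$\C[q]$. The series $\Pi_+F$ and its derivatives converge $q$-adically at
these roots. So, in the $q$-adic sense, $G$ vanishes at $x_j(q)$ to at least
the same order as $\Pi_-$ does. If a series of holomorphic functions
converges both $q$-adically and uniformly near $0$, then its two sums
agree. As $O$ is connected, the same vanishing holds analytically on $O$.
Hence $G/\prod_{k_j\le0}(x-x_j(q))$ is holomorphic on $O\times\C$. It equals
$\Pi_+F$ up to a monomial in $q$, and $\Pi_+$ has no zeros for $|q^kx|<1$.
\end{proof}

We need the following known facts. Let $\mathcal R(x)$ denote the action of
the universal $R$-matrix on a pair of finite dimensional modules. It is a
power series in the ratio $x$ of the homogeneous parameters.

\begin{thm}\label{thm:qkz}\hfill

{\rm(a) (\cite[Appendix A]{AK}, \cite{OhS} and the references there.)}
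For two fundamental modules, $\mathcal R(x)$ is the product of a rational
matrix $R(x)$ and finitely many scalars
$(\zeta q^kx;q^{2N})_\infty^{\pm1}$. The poles of $R(x)^{\pm1}$ have the form
$x=\zeta q^k$. Here $\zeta$ stands for roots of unity.

{\rm(b) (\cite{FR}, see also \cite{IIJMNT}.)}
Let $\Phi^1:V(\mu)\to\tV(\nu)\ot M_1$ and $\Phi^2:V(\la)\to\tV(\mu)\ot M_2$
be $U$-linear, with $M_1$, $M_2$ finite dimensional. Let $d$ be the
homogeneous degree on $V(\mu)$, which counts the operators $f_0$. Then
$\psi(x)=(u_\nu,\Phi^1x^d\Phi^2u_\la)\in(M_1\ot M_2)[[x]]$ satisfies
\begin{equation*}
\psi(x)=A(x)\psi(px),\qquad p=q^{2(\mu+\rho,\delta)} .
\end{equation*}
Here $A(x)$ is a product of some $\mathcal R(q^kx)^{\pm1}$ and diagonal
matrices of powers of $q$. The eigenvalues of $A(0)$ are powers of $q$.
\end{thm}

\begin{lem}\label{lem:tame}
Let $X$ and $Y$ be operators of the form $\Phi_v$, $\Phi_v^*$, $\Psi_v$ or
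$\Psi_v^*$, with $v$ a weight vector. For weight vectors $u$, $u'$, we have
$(u',Xt^DYu)=t^jF(t^N)$ for an integer $j$ and a tame series $F$.
\end{lem}
\begin{proof}
The classical weight of $Yu$ is fixed, so the degrees that occur are
congruent modulo $N$. By Lemma~\ref{lem:cross} we may assume that there are
no stars. By \eqref{eq:int}, our series is then a linear combination over
$\R(q)[t^{\pm1}]$ of such series with $u$ and $u'$ highest weight vectors.
So we must show that $\psi$ is tame when $M_1,M_2\in\{V,V^\vee\}$.

The universal $R$-matrix is compatible with tensor products and
subquotients. Hence $\mathcal R^{\pm1}$ and $A$ are tame, by
Lemma~\ref{lem:unitary} and Theorem~\ref{thm:qkz}(a). Choose $S$ and $\Pi$
for $A$, and put $G=\Pi A$ and $\phi=\psi\prod_{j\ge0}\Pi(p^jx)$. Then
$\phi(x)=G(x)\phi(px)$, that is,
\begin{equation*}
(1-p^nG_0)\phi_n=\sum_{j<n}G_{n-j}\,p^j\phi_j .
\end{equation*}
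There is $n_0$ such that $1-p^nG_0$ is invertible on $\disc\setminus S$ for
all $n\ge n_0$. Add to $S$ the poles of the $\psi_n$ with $n<n_0$. On a
compact subset of $\disc\setminus S$, and for any $r>0$, there is a constant
$C$ with
\begin{equation*}
r^n\|\phi_n\|\le C\sum_{j<n}|p|^j\,r^j\|\phi_j\|\qquad(n\ge n_0).
\end{equation*}
As $\prod_j(1+C|p|^j)$ converges, $r^n\|\phi_n\|$ is uniformly bounded on
that set. So $\psi$ is tame.
\end{proof}

Let $\check R(z):V\ot V_z\to V_z\ot V$ be the $U$-linear map that is the
identity on the weight space of weight $2\la_0$. It is rational in $q$
and $z$.

\begin{lem}\label{lem:R}
For $0<q<1$ and $|z|=1$, the matrix $\check R(z)$ is regular and unitary.
Moreover, $\check R(1)=1$.
\end{lem}
\begin{proof}
For a constant $z\in\C^\times$, the module $V\ot V_z$ is irreducible, since
its crystal is connected and has a weight of multiplicity one. So
$\check R$ has no pole at $z$, because the leading coefficient of a pole
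would be a nonzero homomorphism with a kernel. Irreducibility also gives
$\check R(1)=1$. If $|z|=1$, the Hermitian extension of the form is
admissible on $V_z$, and so $\check R(z)^*\check R(z)=1$.

Up to the flip and a diagonal change of basis, $\check R$ is $\mathcal R$
multiplied by the top entry of $\mathcal R^{-1}$, and this product is tame.
Hence its poles in $z\ne0$ satisfy $z^N=\zeta q^k$, and $k\ne0$ by the above.
A pole along $q=q_0\in(0,1)$ is excluded by unitarity.
\end{proof}

Now fix $q\in(0,1)$. Then $V$ is a finite dimensional Hilbert space. Let
$\cH_\la$ be the Hilbert completion of $V(\la)$, and put
\begin{equation*}
\Om_\la=Z_\la^{-1/2}q^D\in\End\cH_\la,\qquad
\cH=\bigoplus_{\la\in\oP_l^+}\cH_\la,\qquad \Om=\bigoplus_\la\Om_\la .
\end{equation*}

\begin{thm}\label{thm:unitary}
After division by positive constants depending continuously on $q$, the
vertex operators extend to unitary operators
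\begin{equation*}
\Phi:\cH_\la\to\cH_{\sigma\la}\ot V,\qquad
\Psi:\cH_{\sigma\la}\to\cH_\la\ot V^\vee .
\end{equation*}
They have the following properties.

{\rm(a)} $\Psi_v\Om=\Om\Phi_v^*$ for all real vectors $v\in V$.

{\rm(b)} There is $\kappa\in(0,\frac12]$, independent of $q$, such that
$\|r^D\Psi_v^*u\|<\infty$ for all $u\in V(\la)$ and $0<r<q^{-\kappa}$.

{\rm(c)} Put $\Phi(z_1,z_2)=(\Phi(z_1)\ot1)\Phi(z_2)$. For $|z_1|=|z_2|=1$,
the operators $(1\ot\check R(z_2/z_1))\Phi(z_1,z_2)$ and $\Phi(z_2,z_1)$
agree on each $\cH_\la$ up to a scalar of modulus one.
\end{thm}
\begin{proof}
By Proposition~\ref{prop:formal} for $V$ and $V^\vee$, the coefficients of
the series in Lemma~\ref{lem:tame} tend to zero $q$-adically. For regular
vectors they have no poles in $(0,1)$. So Lemma~\ref{lem:transfer} applies to
all these series. In particular, $g_\la$ is the expansion of a function that
is analytic on $[0,1)$, and $g_\la\ge\|w_\la\|^2>0$ on $(0,1)$. The
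identities $\Phi^*\Phi=g_\la$ and $\Phi\Phi^*=g_\la$ between matrix elements
continue analytically from $q=0$ to $(0,1)$. Hence $g_\la^{-1/2}\Phi$ is
unitary. The same argument applies to $\Psi$.

By Lemma~\ref{lem:cross}, the normalized operators satisfy
$\Psi_vq^D=Cq^D\Phi_v^*$ on $\cH_{\sigma\la}$ for some $C>0$. Summing the
squares of the Hilbert--Schmidt norms over an orthonormal basis of $V$ gives
$Z_{\sigma\la}=C^2Z_\la$. This proves (a). The series
$(u,\Psi_vr^{2D}\Psi_v^*u)$ converges for $qr^{2N}<1$, which gives (b) with
$\kappa=1/(2N)$.

For (c), let $q$ first be an indeterminate. By Proposition~\ref{prop:formal},
\begin{equation*}
\Phi(z_2,z_1)^{-1}(1\ot\check R(z_2/z_1))\Phi(z_1,z_2)
\end{equation*}
is a continuous endomorphism of $\hL(\la)[q^{-1}]$ commuting with the
Kashiwara operators. It is a scalar, because $u_\la$ spans the common kernel
of the $\eit$ and generates $L(\la)$ under the $\fit$. So all $2\times2$
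minors formed from the matrix elements of the two operators in (c) vanish.
By Lemma~\ref{lem:transfer} they vanish for $q\in(0,1)$. Both operators are
then unitary, and (c) follows.
\end{proof}

From now on, $\Phi$ and $\Psi$ denote these unitary operators. Iterating
$\Phi$, we obtain unitary operators
\begin{equation*}
\Phi(z_1,\dots,z_n):\cH_\la\to\cH_{\sigma^n\la}\ot V^{\ot n}\qquad(|z_j|=1).
\end{equation*}
We write $\Phi^{(n)}=\Phi(1,\dots,1)$. This is the path realization at
$q\ne0$.

\section{The transfer matrix}

Choose a real orthonormal weight basis $\{v_a\}$ of $V$, and write
$\Phi_a$ and $\Psi_a$ for the corresponding components, viewed as operators on
$\cH$. Theorem~\ref{thm:unitary} gives
\begin{equation}\label{eq:cuntz}
\sum_a\Phi_a^*\Phi_a=\sum_a\Psi_a^*\Psi_a=1,\quad
\Phi_a\Phi_b^*=\Psi_a\Psi_b^*=\delta_{ab},\quad
\Phi_a\Om=\Om\Psi_a^* .
\end{equation}
For $|z|=1$, the operators $\Phi_a(z)=z^D\Phi_az^{-D}$ and
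$\Psi_a(z)=z^D\Psi_az^{-D}$ satisfy the same relations.

Let $\cF_\la=\cH_\la\ot\cH_\la^*$ be the space of Hilbert--Schmidt operators
on $\cH_\la$, and let $\cF=\bigoplus_\la\cF_\la$. Each $\Om_\la$ is a unit
vector of $\cF_\la$. The space $\cF$ is graded by $\bD=[D,\cdot\,]$. We call
$X\in\cF$ \emph{finite} if it is a finite sum of operators
$|u\rangle\langle u'|$ with $u,u'\in V(\la)$.

\begin{defi}[\cite{DFJMN,JM}]
For $|z|=1$, the \emph{transfer matrix} is the operator on $\cF$ given by
\begin{equation*}
T(z)X=\sum_a\Phi_a(z)\,X\,\Psi_a(z).
\end{equation*}
\end{defi}

\noindent
It maps $\cF_\la$ to $\cF_{\sigma\la}$. We write $T=T(1)$. Then
$T(z)=z^{\bD}Tz^{-\bD}$, and its Fourier coefficient $T_n$ is homogeneous of
degree $n$. For a bounded operator $Y$ on $\cH$ preserving each $\cH_\la$, put
\begin{equation*}
\cE_z(Y)=\sum_a\Phi_a(z)^*\,Y\,\Phi_a(z),\qquad \cE=\cE_1 .
\end{equation*}

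\begin{lem}\label{lem:T}\hfill

{\rm(a)} The operators $T(z)$ with $|z|=1$ are unitary and commute with each
other. We have $T(z)\Om_\la=\Om_{\sigma\la}$ and
$T(z)^{-1}(Y\Om)=\cE_z(Y)\Om$.

{\rm(b)} For finite $X$, the series $T(z)X=\sum_nz^nT_nX$ converges
absolutely in the annulus $q^{\kappa}<|z|<q^{-1-\kappa}$.

{\rm(c)} For $|z|=1$, the operator $T(q^{-1}z)$ is unitary, and
$T(q^{-1}z)X^*=(T(z)X)^*$.
\end{lem}
\begin{proof}
The adjoint of $T(z)$ is $X\mapsto\sum_a\Phi_a(z)^*X\Psi_a(z)^*$. So
\eqref{eq:cuntz} gives the unitarity and the two formulas in (a). We have
$\cE_{z_2}\cE_{z_1}(Y)=\Phi(z_1,z_2)^*(Y\ot1\ot1)\Phi(z_1,z_2)$, which is
symmetric in $z_1$ and $z_2$ by Theorem~\ref{thm:unitary}(c). As the vectors
$Y\Om$ are dense in $\cF$, the operators $T(z)$ commute.

Let $X=|u\rangle\langle u'|$ with $u$ and $u'$ homogeneous. For $r>0$,
\begin{equation*}
r^{\bD}TX=\sum_a|r^D\Phi_au\rangle\langle r^{-D}\Psi_a^*u'| ,
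\end{equation*}
and $\Phi_au$ is a multiple of $q^D\Psi_a^*u$. By
Theorem~\ref{thm:unitary}(b), this vector has finite norm for
$q^\kappa<r<q^{-1-\kappa}$. This proves (b).

On matrix elements we have
\begin{equation*}
T(q^{-1})X=\sum_a\Om^{-1}\Phi_a\Om\,X\,\Om^{-1}\Psi_a\Om
=\sum_a\Psi_a^*X\Phi_a^*=(TX^*)^* .
\end{equation*}
Conjugating by $z^{\bD}$, we obtain (c).
\end{proof}

Put $q=e^{-\eta}$. Let $G(z,w)$ be the Green function of the annulus
$1<|z|<q^{-1}$, with singularity $-\log|z-w|$. The Poisson kernel
$P(w)=\partial_rG(r,w)|_{r=1}$ is positive, and it is given by
\begin{equation}\label{eq:poisson}
P(e^{s+i\phi})=1-\frac s\eta
+\sum_{n\ne0}\frac{\sinh n(\eta-s)}{\sinh n\eta}\,e^{in\phi}
\qquad(0<s<\eta).
\end{equation}
Let $\Sigma=\{w\mid q^{-\kappa}\le|w|\le q^{-1+\kappa}\}$, and define
\begin{equation}\label{eq:const}
\gamma=\min_{w\in\Sigma}P(w)>0,\qquad
\theta=\max_{w\in\Sigma}e^{-G(q^{-1/2},\,w)}<1 .
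\end{equation}
Both constants depend continuously on $q$.

\begin{prop}\label{prop:spec}
There is a unitary isomorphism $\cF\cong L^2(\Xi)$, for some measure space
$\Xi$, under which $T(z)$ is multiplication by a function
$\xi\mapsto\tau_\xi(z)$ for all $1\le|z|\le q^{-1}$. For almost every $\xi$,
the function $\tau_\xi$ is holomorphic near this closed annulus, its zeros
$w_1,\dots,w_m$ in the annulus lie in $\Sigma$, and
\begin{equation}\label{eq:zeros}
-\log|\tau_\xi(z)|=\sum_{j=1}^mG(z,w_j),\qquad
-\frac{\tau_\xi'(1)}{\tau_\xi(1)}=\sum_{j=1}^mP(w_j).
\end{equation}
\end{prop}
\begin{proof}
The $T(z)$ with $|z|=1$ generate an abelian von Neumann algebra, which
contains the $T_n$. We realize it by multiplication operators, so that $T_n$
becomes a function $t_n(\xi)$. By Lemma~\ref{lem:T}(b), the sum
$\sum_nr^n|t_n(\xi)X(\xi)|$ is finite almost everywhere, for each finite $X$
and each rational $r\in(q^\kappa,q^{-1-\kappa})$. A countable dense set of
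finite vectors has no common zero outside a null set. Hence
$\tau_\xi(z)=\sum_nt_n(\xi)z^n$ is holomorphic for
$q^\kappa<|z|<q^{-1-\kappa}$, for almost every $\xi$. It represents $T(z)$
on the finite vectors.

Apply the unitarity of $T(z)$ at countable dense sets of points on the circles
$|z|=1$ and $|z|=q^{-1}$. We find that, for almost every $\xi$, we have
$|\tau_\xi|=1$ on both circles. In particular $|\tau_\xi|\le1$ between them,
so $T(z)$ extends to a contraction there. By reflection,
$\tau_\xi(z)\overline{\tau_\xi(1/\bar z)}=1$ for $q^\kappa<|z|<q^{-\kappa}$,
so there are no zeros in this region. The same argument applies at the outer
circle. Thus the zeros lie in $\Sigma$.

The two sides of the first formula in \eqref{eq:zeros} differ by a harmonic
function that vanishes on the boundary, so they are equal. Since
$\tau_\xi'(1)/\tau_\xi(1)$ is real, the second formula is the radial derivative
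of the first.
\end{proof}

Let $\bH$ be the self-adjoint operator of multiplication by
$-\tau_\xi'(1)/\tau_\xi(1)$. It is a function of the operators $T^{-1}T(z)$,
so it preserves each $\cF_\la$. Let $\cF^0$ be the subspace on which $m=0$,
that is, on which $\tau_\xi$ is constant. Thus $X\in\cF^0$ if and only if
$T(z)X$ does not depend on $z$. By \eqref{eq:zeros}, $\bH$ vanishes on
$\cF^0$, and
\begin{equation}\label{eq:gap}
\bH\ge\gamma,\qquad \|T(q^{-1/2})\|\le\theta\qquad\text{on }(\cF^0)^\perp .
\end{equation}
It remains to find $\cF^0$. We call the homogeneous components of the
$\Phi_a$ the \emph{modes}.

\begin{lem}\label{lem:cyclic}
For all but finitely many $q\in(0,1)$, the space $\bigoplus_\la V(\la)$ is
generated from the vectors $u_\la$ by the modes.
\end{lem}
\begin{proof}
The subspace $M$ generated in this way is spanned by weight vectors. By the
second relation in \eqref{eq:int}, it is stable under $f_i$ as soon as it
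contains all the $f_iu_\mu$. Let $\mu=\sigma\la$ and $\mu(h_i)>0$. Since
$e_i\Phi u_\la=0$, the component of $\Phi u_\la$ in
$V(\mu)_{\mu-\alpha_i}\ot V$ is a nonzero multiple of
$f_iu_\mu\ot e_iw_\la$. As $\vep_i(b_\la)>0$, the vector $e_iw_\la$ vanishes
for only finitely many $q$.
\end{proof}

\begin{prop}\label{prop:kernel}
For every $q\in(0,1)$, the space $\cF^0$ is spanned by the $\Om_\la$.
\end{prop}
\begin{proof}
Suppose first that $q$ is as in Lemma~\ref{lem:cyclic}. The space $\cF^0$ is
the common kernel of the $T_n$ with $n\ne0$. So it is graded by $\la$ and by
$\bD$, and $T$ preserves the degree on it. By Lemma~\ref{lem:T}(c), it is
stable under $X\mapsto X^*$. Thus it is enough to consider
$X\in\cF^0\cap\cF_\la$ of degree $d\le0$. If $d<0$, then $Xu_\la=0$. If $d=0$,
we subtract a multiple of $\Om_\la$ to arrange this. We will show that $X=0$.

Put $X_n=T^nX$ for $n\in\Z$. Then $X_{n+1}=T(z)X_n$ for all $|z|=1$, and
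\eqref{eq:cuntz} gives
\begin{equation*}
X_{n+1}\Psi_a(z)^*=\Phi_a(z)X_n .
\end{equation*}
Each homogeneous component of $\Psi_a^*$ is a nonzero multiple of the
corresponding mode. Hence, for every mode $Y$, the operator $X_{n+1}Y$ is a
nonzero multiple of $YX_n$. Some mode of degree zero sends $u_{\sigma^n\la}$
to a nonzero multiple of $u_{\sigma^{n+1}\la}$, and $X_nu_{\sigma^n\la}$ is a
multiple of $u_{\sigma^n\la}$. It follows that $X_nu_{\sigma^n\la}=0$ for all
$n\in\Z$. So $X$ kills every vector of $V(\la)$ obtained from a highest
weight vector by modes, and $X=0$.

Let $QX=\sum_\la\langle\Om_\la,X\rangle\Om_{\sigma\la}$. By \eqref{eq:gap}, we
have shown that
\begin{equation}\label{eq:contr}
\|T(q^{-1/2})-Q\|\le\theta
\end{equation}
for all but finitely many $q$. Choose orthonormal weight bases of $V$ and of the
$V(\la)$ that depend continuously on $q$. The matrix elements of
$T(q^{-1/2})-Q$ are then continuous, so \eqref{eq:contr} holds for all
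$q\in(0,1)$. Since $T(q^{-1/2})$ is isometric on $\cF^0$, no nonzero vector
of $\cF^0$ is orthogonal to all the $\Om_\la$.
\end{proof}

\section{The ground states}

Place a copy of $V$ at each site $k\in\Z$. As for paths, $k$ increases to the
left. Let $\mathfrak A$ be the $C^*$-algebra generated by the \emph{local}
observables, that is, the operators on finitely many sites. Let
$\mathfrak A_+$ and $\mathfrak A_-$ be the subalgebras for the sites $k\ge0$
and $k<0$. Let $\mathsf s$ be the shift $k\mapsto k+1$. By Lemma~\ref{lem:R},
the matrix $h=\check R'(1)$ is Hermitian.

\begin{defi}
The \emph{spin chain} attached to $V$ has the Hamiltonian
\begin{equation*}
H=\sum_{k\in\Z}h_{k+1,k}.
\end{equation*}
A state $\omega$ of $\mathfrak A$ is a \emph{ground state} if
$\omega(A^*[H,A])\ge0$ for all local $A$ (see \cite{BR}).
\end{defi}

For $A$ supported on the sites $0,\dots,n-1$, put
\begin{equation*}
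\pi_+(A)=\Phi^{(n)*}(1\ot A)\Phi^{(n)} .
\end{equation*}
Since $\Phi$ is unitary, this defines a representation of $\mathfrak A_+$ on
each $\cH_\la$, and $\pi_+(\mathsf sA)=\cE(\pi_+(A))$. Let $\pi(A)$ be left
multiplication by $\pi_+(A)$ on $\cF$. By \eqref{eq:cuntz},
\begin{equation}\label{eq:shift}
\pi(\mathsf sA)=T^{-1}\pi(A)T .
\end{equation}
This formula extends $\pi$ to a representation of $\mathfrak A$ on each
$\cF_\la$. Again by \eqref{eq:cuntz}, the matrix unit $E_{ab}$ at the site $-1$
acts as right multiplication by $\Psi_b^*\Psi_a$. Conjugation by $T$ takes right
multiplication by $Y$ to right multiplication by $\sum_a\Psi_a^*Y\Psi_a$. So
$\pi(\mathfrak A_-)$ consists of the right multiplications by the operators of
the representation $\pi_+$ attached to $V^\vee$.

We define the states
$\omega_\la(A)=\langle\Om_\la,\pi(A)\Om_\la\rangle$. They satisfy
$\omega_\la\circ\mathsf s=\omega_{\sigma\la}$, and
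\begin{equation}\label{eq:trace}
\omega_\la(E_{a_{n-1}b_{n-1}}\ot\cdots\ot E_{a_0b_0})
=\frac1{Z_\la}\tr_{\cH_\la}\bigl(q^{2D}\,
\Phi_{a_0}^*\cdots\Phi_{a_{n-1}}^*\Phi_{b_{n-1}}\cdots\Phi_{b_0}\bigr).
\end{equation}
This is the trace formula of \cite{IIJMNT,JM}.

\begin{lem}\label{lem:H}
For local $A$, the vector $\pi(A)\Om_\la$ lies in the domain of $\bH$, and
$\bH\pi(A)\Om_\la=\pi([H,A])\Om_\la$.
\end{lem}
\begin{proof}
Since $T$ commutes with $\bH$, we may assume by \eqref{eq:shift} that $A$ is
supported on the sites $0,\dots,n-3$. Let $z=e^{i\phi}$, and regard
$\mathsf sA$ as an operator on the sites $0,\dots,n$. Then
\begin{equation*}
\cE_z(\pi_+(A))=\Phi(1,\dots,1,z)^*\,(1\ot\mathsf sA)\,\Phi(1,\dots,1,z).
\end{equation*}
We move $z$ to the left by Theorem~\ref{thm:unitary}(c). With
$W=\check R_{n,n-1}(z)\cdots\check R_{1,0}(z)$, the right side becomes
\begin{equation*}
\Phi(z,1,\dots,1)^*\,\bigl(1\ot W(\mathsf sA)W^{-1}\bigr)\,\Phi(z,1,\dots,1).
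\end{equation*}
Now $W(\mathsf sA)W^{-1}=\mathsf sA+i\phi[H,\mathsf sA]+O(\phi^2)$. The first
two terms act trivially on the site $n$, so for them the unitary factor
$\Phi(z)$ cancels. By Lemma~\ref{lem:T}(a), we get
\begin{equation*}
T(z)^{-1}\pi(A)\Om=T^{-1}\bigl(\pi(A)+i\phi\,\pi([H,A])\bigr)\Om+O(\phi^2)
\end{equation*}
in norm. On the other hand, the derivative of $\tau_\xi(1)/\tau_\xi(e^{i\phi})$
at $\phi=0$ is $-i\tau_\xi'(1)/\tau_\xi(1)$. A limit in $L^2(\Xi)$ agrees with
the pointwise limit, and the lemma follows.
\end{proof}

We can now prove our main result. Recall the constants $\gamma>0$ and
$\theta<1$ of \eqref{eq:const}. A unitary character $t$ of $\oP$ acts on $V$ and
on $\cH_\la$ through the weights, and we put
$\chi_\la(t)=Z_\la^{-1}\tr_{\cH_\la}(t\,q^{2D})$.

\begin{thm}\label{thm:main}
Let $V$ be a perfect representation of level $l$, let $0<q<1$, and let
$\la\in\oP_l^+$.

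{\rm(a)} The algebra $\mathfrak A_+$ acts irreducibly on $\cH_\la$, and
$\mathfrak A$ acts irreducibly on $\cH_\la\ot\cH_\la^*$. Hence $\omega_\la$ is
pure, and its density matrix on the half-chain is $q^{2D}/Z_\la$.

{\rm(b)} The state $\omega_\la$ is a ground state of $H$ with a spectral gap:
for all local $A$,
\begin{equation*}
\omega_\la(A^*[H,A])\ge\gamma\bigl(\omega_\la(A^*A)-|\omega_\la(A)|^2\bigr).
\end{equation*}

{\rm(c)} The states $\omega_\la$ $(\la\in\oP_l^+)$ are pairwise distinct.

{\rm(d)} For $A\in\mathsf s^n\mathfrak A_+$ and $A'\in\mathfrak A_-$, where
$n\ge0$, we have
\begin{equation*}
|\omega_\la(AA')-\omega_\la(A)\omega_\la(A')|\le\theta^n\|A\|\,\|A'\| .
\end{equation*}

{\rm(e)} For $t^{\ot n}$ acting on the sites $0,\dots,n-1$, we have
\begin{equation*}
\bigl|\omega_\la(t^{\ot n})-\chi_\la(t)\overline{\chi_{\sigma^n\la}(t)}\bigr|
\le\theta^n .
\end{equation*}
\end{thm}
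\begin{proof}
Part (b) follows from Lemma~\ref{lem:H}, \eqref{eq:gap} and
Proposition~\ref{prop:kernel}.

For $X\in\cF_\la$, put $JX=\Om^{1/2}X\Om^{1/2}$. By H\"older's inequality, the
trace norm of $JX$ is at most the Hilbert--Schmidt norm $\|X\|_2$. Also
$\tr JX=\langle\Om_\la,X\rangle$. For finite $X$, a comparison of matrix
elements gives
\begin{equation*}
JT(q^{-1/2})X=\sum_a\Phi_a\Om^{1/2}X\Om^{-1/2}\Psi_a\Om
=\sum_a\Phi_a(JX)\Phi_a^* .
\end{equation*}
The two outer terms then agree for all $X$ by continuity. Iterating and using
\eqref{eq:gap} and Proposition~\ref{prop:kernel}, we obtain
\begin{equation}\label{eq:mix}
\bigl|\tr(\cE^n(Y)JX)-\tr(JX)\tr(Y\Om_{\sigma^n\la}^2)\bigr|
\le\theta^n\|Y\|\,\|X\|_2
\end{equation}
for every bounded operator $Y$ on $\cH_{\sigma^n\la}$.

We deduce (a) by a standard argument for endomorphisms of this kind
(cf.\ \cite{BJKW}). Let $C$ be a bounded operator on $\cH_\la$ commuting with
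$\pi_+(\mathfrak A_+)$. Then $\Phi^{(n)}C\Phi^{(n)*}$ commutes with
$1\ot\End V^{\ot n}$. Hence $C=\cE^n(Y_n)$ for an operator $Y_n$ with
$\|Y_n\|=\|C\|$. Letting $n\to\infty$ in \eqref{eq:mix}, we see that
$\tr(C\,JX)=0$ whenever $\tr JX=0$. The image of $J$ contains all finite
operators, so $C$ is a scalar. Thus $\pi_+$ is irreducible on $\cH_\la$. The
same holds for $V^\vee$. So the weak closure of $\pi(\mathf A)$ contains all left
and right multiplications on $\cF_\la$, which proves (a).

In (d), $\pi(A)$ is left multiplication by some $\cE^n(Y)$ and $\pi(A')$ is
right multiplication by some $Y'$, with $\|Y\|\le\|A\|$ and
$\|Y'\|\le\|A'\|$. Apply \eqref{eq:mix} to
$X=\Om_\la^{1/2}Y'\Om_\la^{1/2}$, for which $\|X\|_2\le\|Y'\|$.

Since $\Phi$ preserves classical weights, we have
$\pi_+(t^{\ot n})=\cE^n(t^{-1})\,t$. So (e) is \eqref{eq:mix} with
$X=t\Om_\la$ and $Y=t^{-1}$.

Finally, suppose that $\omega_\la=\omega_\mu$. By (a), there is a unitary
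operator $C:\cH_\la\to\cH_\mu$ intertwining the actions of $\mathfrak A_+$ and
the density matrices. It therefore intertwines the operators $D$. Each $t$
implements the same automorphism of $\mathfrak A_+$ on both spaces. By
irreducibility, $C$ intertwines the operators $t$ up to a scalar, which is found
by evaluating at $u_\la$. Hence $e^{-\la}\ch V(\la)=e^{-\mu}\ch V(\mu)$.
Comparing the $\alpha_i$-strings through the highest weights gives $\la=\mu$.
\end{proof}

The Fourier coefficients of $\chi_\la(t)$ are the quotients of the string
functions of $V(\la)$ by its character, specialized at
$e^{-\alpha_i}=q_i^2$. These are the 1-point functions of \cite{KMN1}. Part (e)
says that the total weight of a long block of sites is distributed, up to an
exponentially small error in the characteristic function, as the difference of
two independent weights with these laws.

For the XXZ chain we can locate the zeros exactly. Let $K$ and $k'$ be the
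complete elliptic integral and the complementary modulus for the nome
$q=e^{-\eta}$. Put
\begin{equation*}
\epsilon(\phi)=2\sinh\eta\sum_{n\in\Z}\frac{e^{2in\phi}}{\cosh n\eta}
=\frac{4K\sinh\eta}{\pi}\,\dn\frac{2K\phi}{\pi}.
\end{equation*}
This is the spinon energy predicted by the Bethe ansatz (see \cite{JM}).

\begin{thm}\label{thm:xxz}
Let $\g$ be of type $A_1^{(1)}$, let $l=1$, and let $\eta>0$. Then
$\omega_{\La_0}$ and $\omega_{\La_1}$ are pure ground states of
\begin{equation*}
H_{\mathrm{XXZ}}=\sum_{j\in\Z}\bigl(\sigma^x_j\sigma^x_{j+1}
+\sigma^y_j\sigma^y_{j+1}+\cosh\eta\;\sigma^z_j\sigma^z_{j+1}\bigr).
\end{equation*}
In their GNS representations, every nonzero point of the spectrum of the
Hamiltonian has the form $\epsilon(\phi_1)+\cdots+\epsilon(\phi_n)$, with
$\phi_j\in\R$ and $n\ge2$ even. In particular, the gap is at least
$8Kk'\sinh\eta/\pi$.
\end{thm}
\begin{proof}
Take $s_0=s_1=1$. The module $V\cong V^\vee$ has a basis $v_\pm$ with
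$f_1v_+=e_0v_+=v_-$. Put $a=v_-\ot v_+$ and $b=v_+\ot v_-$. Applying $f_1$ and
$e_0$ to $v_+\ot v_+$ gives
\begin{equation*}
\check R(z)(a+qz^{-1}b)=z^{-1}a+qb,\qquad \check R(z)(qa+zb)=qza+b .
\end{equation*}
Also, $\check R(z)$ fixes $v_\pm\ot v_\pm$. Differentiating at $z=1$, we find
\begin{equation*}
2\sinh\eta\cdot h=\sigma^x\ot\sigma^x+\sigma^y\ot\sigma^y
+\cosh\eta\,(\sigma^z\ot\sigma^z-1).
\end{equation*}
The vectors $\pi(A)\Om_\la$ with $A$ local form a core for the GNS Hamiltonian
\cite[\S6.2]{BR}. By Lemma~\ref{lem:H}, this Hamiltonian is
$2\sinh\eta\cdot\bH$.

Here the series $\psi(x)$ of Theorem~\ref{thm:qkz} is
$(q^6x;q^4)_\infty/(q^4x;q^4)_\infty$ times a polynomial vector
\cite{DFJMN,JM}. Lemma~\ref{lem:cross} shifts $x$ by $q^{\pm2}$. So only even
exponents occur in the products $\Pi$, and Lemma~\ref{lem:transfer} applies
with $k=2$. We may therefore take $\kappa=\frac12$. Thus all zeros lie on the
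circle $|z|=q^{-1/2}$.

On $\cF$, the operator $(-1)^{\bD}$ is conjugation by the character
$\nu\mapsto(\sqrt{-1})^{\nu(h_1)}$, and this commutes with $T$. Hence
$\tau_\xi$ is even, and its zeros form $n$ pairs $\pm q^{-1/2}e^{i\phi_j}$. By
\eqref{eq:poisson}, each pair contributes $\epsilon(\phi_j)/(2\sinh\eta)$ to
$\bH$. By \eqref{eq:poisson} and \eqref{eq:zeros}, each zero contributes
$-\frac12$ to the winding number of $\tau_\xi$ along $|z|=1$. This winding
number is even, and so is $n$. Finally, the minimum of $\dn$ on $\R$ is $k'$.
\end{proof}

We close with the chain whose crystal is studied in \cite{HK}.

\begin{example}
Let $\g$ be of type $C_2^{(1)}$, with $(s_0,s_1,s_2)=(2,1,2)$, and let $V$ be
the five dimensional perfect representation of level one. Then $\sigma$
exchanges $\La_0$ and $\La_2$, and it fixes $\La_1$. For every $0<q<1$, the
three ground-state walls $Y_{\La_i}$ thus correspond to three distinct pure
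gapped ground states. Two of them have period two, and the third is translation
invariant.

The eigenvalues of the density matrix of $\omega_{\La_i}$ on the half-chain are
indexed by the reduced proper Young walls built on $Y_{\La_i}$. A wall with
$n_j$ added blocks of color $j$ gives the eigenvalue
\begin{equation*}
q^{4n_0+2n_1+4n_2}/Z_{\La_i}.
\end{equation*}
From the realization of the basic representations by five free fermions, we have
\begin{equation*}
Z_{\La_0}=Z_{\La_2}=\prod_{n\ge1}(1+q^{4n})(1+q^{6n}),\qquad
Z_{\La_1}=\prod_{n\ge1}(1+q^{4n-2})(1+q^{6n}).
\end{equation*}
\end{example}

\end{document}
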